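\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ov}{\overline}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\db}{\,\bar{\mathrm{d}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sD}{\mathsf{D}}
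\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sk}{\mathsf{s}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}

\title[Rayleigh scattering among random conductances]{Rayleigh scattering and radiative transfer for waves among random conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the divergence form operator on $\Z^d$, $d\ge2$, with i.i.d.\ uniformly elliptic conductances of arbitrary contrast. The spectral measure of a plane wave with small wave vector $\xi$ is shown to be asymptotically a Cauchy law of half-width $\gamma|\xi|^{d+1}$, with an explicit $\gamma>0$. This is Rayleigh's scattering law. It implies that waves of wavelength $\eps^{-1}$ have a deterministic effective description for times $o(\eps^{-d-1})$, and for no longer. At times of order $\eps^{-d-1}$, their averaged energy density is shown to follow a radiative transfer equation. As a consequence, only a vanishing fraction of the states of energy below $\eps^2$ can be localized on the scale $\eps^{-d-1}$.
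\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
Let $d\ge2$, and let $\omega=(\omega_e)$ be i.i.d.\ non-constant random variables indexed by the edges of $\Z^d$, with values in an interval $[\alpha,\beta]\subset(0,\infty)$. The ratio $\beta/\alpha$ is arbitrary. We set
$$
Hf(x)=\sum_{y\sim x}\omega_{x,y}\,(f(x)-f(y)).
$$
On large scales, $H$ behaves like $-\bar a\Delta$ for a constant $\bar a>0$. In \cite{Mo14}, the accuracy of this approximation is estimated for averaged solutions of the parabolic equation, through the Fourier transform of the averaged heat kernel. This Fourier transform can be written as
$$
\sum_{x\in\Z^d}\E\big[e^{-tH}(0,x)\big]e^{i\xi\cdot x}=\int e^{-ts^2}\,\mu_\xi(\mathrm{d}s)
$$
for a unique probability measure $\mu_\xi$ on $\R_+$, the law of the frequency of the plane wave $e^{i\xi\cdot x}$. These measures govern all averaged linear evolutions at once: for continuous $f$, the operator $\E f(\sqrt H)$ is the Fourier multiplier with symbol $\int f\dd\mu_\xi$.

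Homogenization says that $\mu_\xi$ concentrates near $\sqrt{\bar a}\,|\xi|$. We determine its width and its shape. The width is the obstruction to any deterministic description of the wave equation $\partial_t^2u+Hu=0$. We write this equation as
$$
\psi_t=U_t\psi_0,\qquad U_t=e^{-it\sqrt H},\qquad \psi=\sqrt H u+i\partial_tu .
$$

The constants in our results are built from the corrector $\phi_\theta$ in the direction $\theta\in\R^d$. For an edge $e=(x,x+\mathbf e_i)$, let $\Psi_\theta(e)=\theta\cdot\mathbf e_i+\nabla\phi_\theta(e)$. Let $\omega^e$ be $\omega$ with $\omega_e$ replaced by an independent copy $\omega_e'$. We order the edges lexicographically in $(x,i)$, and let $\mathcal F_e$ be generated by the conductances up to and including $e$. Define
$$
Y_e(\theta,\theta')=\E\big[(\omega_e-\omega'_e)\,\Psi^\omega_\theta(e)\,\Psi^{\omega^e}_{\theta'}(e)\,\big|\,\mathcal F_e\big],\qquad
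\sQ(\theta,\theta')=\sum_{i=1}^d\E\big[Y_{(0,\mathbf e_i)}(\theta,\theta')^2\big],
$$
and, for unit vectors $\theta,\theta'$,
\begin{equation}\label{defgamma}
\sk(\theta,\theta')=\frac{\pi\,\sQ(\theta,\theta')}{2(2\pi)^d\,\bar a^{3/2}},\qquad
\gamma=\frac12\int_{\mathbb S^{d-1}}\sk(\theta,\theta')\dd\theta'.
\end{equation}
Finally, let $\Omega(\xi)$ be the smallest median of $\mu_\xi$.

\begin{thm}[Rayleigh's law]\label{t:ray}
The number $\gamma$ is positive and does not depend on $\theta$. As $\xi\to0$, one has $\Omega(\xi)\sim\sqrt{\bar a}\,|\xi|$, and the law of $|\xi|^{-d-1}(s-\Omega(\xi))$ under $\mu_\xi(\mathrm{d}s)$ converges weakly to the Cauchy law with density $\gamma/(\pi(s^2+\gamma^2))$. Equivalently, for every $T>0$,
\begin{equation}\label{e:ray}
\sup_{0\le t\le T|\xi|^{-d-1}}\Big|\int e^{-its}\mu_\xi(\mathrm{d}s)-e^{-it\Omega(\xi)-\gamma|\xi|^{d+1}t}\Big|\xrightarrow[\xi\to0]{}0 .
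\end{equation}
\end{thm}

We write $\db\xi=(2\pi)^{-d}\dd\xi$, and $b(\sD)$ for the Fourier multiplier with symbol $b$. A \emph{family of long waves} is a family of deterministic unit vectors $\psi^\eps\in\ell^2(\Z^d)$ whose Fourier transforms are supported in $\{\eps/K\le|\xi|\le K\eps\}$, for some fixed $K$.

\begin{cor}[Time of validity of homogenization]\label{c:time}
Let $(\psi^\eps)$ be a family of long waves. If $T_\eps=o(\eps^{-d-1})$, then
$$
\sup_{0\le t\le T_\eps}\E\big\|U_t\psi^\eps-e^{-it\Omega(\sD)}\psi^\eps\big\|^2\xrightarrow[\eps\to0]{}0 .
$$
For every $T>0$ and uniformly over $0\le t\le T\eps^{-d-1}$, the error made by the best deterministic approximation is
$$
\min_{v\in\ell^2(\Z^d)}\E\|U_t\psi^\eps-v\|^2=\int\big(1-e^{-2\gamma|\xi|^{d+1}t}\big)|\hat\psi^\eps(\xi)|^2\db\xi+o(1).
$$
\end{cor}

The next result describes where the scattered energy goes. To a function $b(y,k)$ on $\R^d\times\R^d$, we associate the observable
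$$
\Op_\eps(b)\psi(x)=\int_{[-\pi,\pi]^d}b(\eps^{d+1}x,\eps^{-1}\xi)\,e^{i\xi\cdot x}\hat\psi(\xi)\db\xi .
$$
Let $b_t$ solve the backward radiative transfer equation with $b_0=b$, that is, for $r>0$ and $|\theta|=1$,
\begin{equation}\label{rte}
\partial_tb_t(y,r\theta)=\sqrt{\bar a}\,\theta\cdot\nabla_yb_t(y,r\theta)+r^{d+1}\!\int\sk(\theta,\theta')\big(b_t(y,r\theta')-b_t(y,r\theta)\big)\dd\theta'.
\end{equation}

\begin{thm}[Radiative transfer]\label{t:rte}
For every family of long waves, every $b\in C_c^\infty(\R^d\times\R^d)$ and every $T>0$,
$$
\sup_{0\le t\le T}\Big|\E\big\la U_{\eps^{-d-1}t}\psi^\eps,\Op_\eps(b)\,U_{\eps^{-d-1}t}\psi^\eps\big\ra-\big\la\psi^\eps,\Op_\eps(b_t)\psi^\eps\big\ra\Big|\xrightarrow[\eps\to0]{}0 .
$$
\end{thm}

By comparison with the Laplacian, the number of states per site with energy at most $\eps^2$ is of order $\eps^d$. Most of these states are spread over distances much larger than $\eps^{-d-1}$, in the following sense.

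\begin{cor}\label{c:loc}
Fix $K>0$. Let $\mathcal E_\eps$ be a random orthonormal family of eigenfunctions of $H$, chosen in a measurable and translation covariant way. Assume that each $\varphi\in\mathcal E_\eps$ has eigenvalue at most $\eps^2$, and satisfies $\sum_x|x-x_0|^2|\varphi(x)|^2\le K^2\eps^{-2d-2}$ for some $x_0$. Then $\E\sum_{\varphi\in\mathcal E_\eps}|\varphi(0)|^2=o(\eps^d)$.
\end{cor}

\begin{rem}
We do not identify $\Omega$ beyond its leading order. We give no rate in Theorems~\ref{t:ray} and~\ref{t:rte}, and make no claim about the spectral type of $H$.
\end{rem}

\subsection{Context}
Since \cite{GO11,Mo14}, homogenization errors for elliptic and parabolic equations have been estimated optimally, see \cite{AKM19}. Random fluctuations have size $\eps^{d/2}$, and $\sQ$ is the tensor that describes their Gaussian limit \cite{BSW14,Ro16,MO16,DGO20}. Averaged solutions admit more accurate expansions \cite{Bo18,KL19,Du21,DLP24}. Such results resolve $\mu_\xi$ on the scale $|\xi|$. Theorem~\ref{t:ray} resolves it on the scale $|\xi|^{d+1}$.

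For the wave equation, the longest times we know of are reached in \cite{BG19,DGR24}, by two-scale expansions in the continuum. The residual of these expansions is at best of order $\eps^{d/2}$, and it is accumulated linearly in the macroscopic time. The resulting bounds are therefore effective up to macroscopic times of order $\eps^{-d/2}$ at most, that is, $\eps^{-d/2-1}$ in our units. Corollary~\ref{c:time} replaces $\eps^{-d/2}$ by $\eps^{-d}$, and shows that this is sharp. The lower bounds on localization lengths in \cite{DG23} are derived from the same expansions. They apply to individual eigenfunctions, whereas Corollary~\ref{c:loc} reaches a larger length for most of them.

The attenuation rate $|\xi|^{d+1}$ goes back to Rayleigh \cite{Ra99} for $d=3$, and is a standard prediction in every dimension \cite{JSS83}. Radiative transfer equations for classical waves are derived formally in \cite{RPK96}. Kinetic limits have been proved when the \emph{disorder is weak}, for the Schr\"odinger equation \cite{Sp77,EY00,Ch05} and for lattice waves with random masses \cite{LS07}. For the Schr\"odinger equation, even longer times are reached in \cite{ESY08,BDH25}. Here the medium is fixed, and only the wavelength varies. To our knowledge, neither Rayleigh's law nor a kinetic limit had been proved in this regime for $d\ge2$.

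\subsection{Our approach}
The first step is an exact reduction to weak disorder. We add to the operator a penalization of the long waves, which makes it coercive at the energy of interest. The resolvent tested against long waves then takes the form $(1-A)^{-1}-1$, where $A$ is exponentially local on the scale of the wavelength. The entries of $A$ fluctuate by $\lambda=\eps^{d/2}$ only, whatever the contrast. We never expand the mean of $A$, which contains all the dispersive corrections. The identity is of Birman--Schwinger type, and the locality of $A$ is close in spirit to \cite{MP14}.

The second step is a self-consistent equation for $\E(1-A)^{-1}$, at distance $\lambda^2$ from the spectrum. We borrow the strategy of Black, Drogin and Hern\'andez \cite{BDH25} for the Anderson model. Fluctuations of the resolvent are controlled by $L^4$ norms of its columns, and these are bounded through restriction estimates at a slightly larger distance from the spectrum. In \cite{BDH25}, the latter come from the non-commutative Khintchine inequality. Our perturbation depends nonlinearly on the environment, and we use instead a self-improving entrywise bound followed by interpolation. The induction on the imaginary part and the notation $\prec$ come from random matrix theory \cite{EKYY13}.

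The transport equation follows from the same self-consistent equation, applied to a triangular $2\times2$ system.

\subsection{Organization of the paper}
Section~\ref{s:setting} fixes notation and states the results we quote. The reduction to weak disorder is in section~\ref{s:coarse}, and the self-consistent equation in section~\ref{s:sce}. Section~\ref{s:apriori} provides the resolvent estimates needed to apply it. Theorem~\ref{t:ray} and Corollary~\ref{c:time} are proved in section~\ref{s:ray}, Theorem~\ref{t:rte} and Corollary~\ref{c:loc} in section~\ref{s:rte}.

\section{Setting and classical estimates}\label{s:setting}

Dividing the conductances by $\bar a$, we assume that $\bar a=1$. We take the wavelength as unit of length, and set
$$
\lambda=\eps^{d/2}.
$$
Sites and edges are now those of $\eps\Z^d$, and an integral over sites or edges stands for $\eps^d$ times a sum. Kernels and the norms $\|\cdot\|_p$ refer to this measure. We write $[X]_p=\E[|X|^p]^{1/p}$ and $\la x\ra=1+|x|$. With $\nabla u(e)$ the difference quotient along $e$, the operator $\eps^{-2}H$ becomes $\cH=\nabla^*\omega\nabla$. Wave vectors $k=\xi/\eps$ range over the torus $\eps^{-1}[-\pi,\pi)^d$, and $e_k(x)=e^{ik\cdot x}$. All limits are as $\eps\to0$.

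If $K$ is a stationary random operator, then $\bar K=\E K$ is a convolution, with kernel $\bar K(x,y)$ and symbol $\bar K(k)$. Let $\mathcal V_k$ be the space of random functions $u$ such that $u/e_k$ is stationary and square-integrable, with scalar product $\la u,v\ra_*=\E[\ov{u(0)}v(0)]$. Stationary operators whose kernel is dominated by an integrable function of $x-y$ act on $\mathcal V_k$, compatibly with adjoints, and $\bar K(k)=\la e_k,Ke_k\ra_*$. On $\mathcal V_k$, a smooth multiplier $b(\sD)$ has norm at most $\sup|b|$, and $\cH$ is bounded, self-adjoint and non-negative. The spectral measure of $\eps\sqrt{\cH}$ at $e_k$ is $\mu_{\eps k}$.

We quote the following four results.

\smallskip\noindent(Q1) \cite{CKS87} For every $\omega$ and $t>0$, $\|e^{-t\cH}\|_{2\to\infty}\le Ct^{-d/4}$.

\smallskip\noindent(Q2) \cite[Theorem~1]{MaO15} Let $g(e,y)$ be the gradient along $e$ of the Green function of $\cH$ with pole at $y$, so that $\nabla u(e)=\int g(e,y)\cH u(y)\dd y$ for exponentially decaying $u$. For every $p<\infty$, one has $[g(e,y)]_p\le C_p(\eps+|e-y|)^{1-d}$.

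\smallskip\noindent(Q3) \cite{PV81,Ku83} For a Schwartz function $f$, let $v=(1+\cH)^{-1}f$ and $\bar v=(1-\Delta)^{-1}f$. Then
$$
\E\int|v-\bar v|^2\dd x+\E\int|\nabla v(e)-\Psi_{\nabla\bar v(e)}(e)|^2\dd e\to0 .
$$
Moreover, $\Psi_\theta(e)$ has finite moments of every order \cite{BMN17}.

\smallskip\noindent(Q4) \cite{BBLM05} Let $X$ be a function of independent variables, and let $X^j$ be obtained by resampling the $j$-th one. For $p\ge2$, one has $[X-\E X]_p\le C_p\big[(\sum_j|X-X^j|^2)^{1/2}\big]_p$.

\smallskip
For a deterministic $\phi>0$, we write $X\prec\phi$ if $[X]_p\le C_{p,\delta}\,\eps^{-\delta}\phi$ for all $p<\infty$ and $\delta>0$, uniformly over the sites and wave vectors on which $X$ depends. Such bounds can be multiplied, and they pass to a maximum over $\eps^{-C}$ indices.

A quantity is \emph{negligible} if it is surely $O(\eps^n)$ for every $n$. A kernel is \emph{tempered} if it is surely bounded by $\eps^{-C}\exp(-\eps^C|x-y|)$ for some $C$. By the Combes--Thomas estimate, $(\cH-z)^{-1}$ is tempered when $\Im z$ is at least a power of $\eps$. A norm of a row or column of a tempered kernel can be restricted to a ball of radius $\eps^{-C'}$ at a negligible cost, and we do so without comment.

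\begin{lem}\label{l:Q}
The form $Y_e(\theta,\theta')$ is symmetric, and $\sQ(\theta,\theta)>0$ for $\theta\ne0$.
\end{lem}
\begin{proof}
Regularize the corrector equation by a mass term. The rank-one perturbation formula gives $\Psi^\omega_\theta(e)=(1+(\omega'_e-\omega_e)r)\Psi_\theta^{\omega^e}(e)$, where $r\in[0,1/\omega_e]$ is the mixed second difference of the massive Green function at $(e,e)$. Removing the mass, we get $\Psi^\omega_\theta(e)=c_e\Psi_\theta^{\omega^e}(e)$ with $c_e\in[\alpha/\beta,\beta/\alpha]$ independent of $\theta$. This proves the symmetry. Since $(\omega,\omega^e)$ is exchangeable,
$$
\E[\omega_eY_e(\theta,\theta)]=\tfrac12\E\big[(\omega_e-\omega_e')^2\Psi_\theta^\omega(e)\Psi_\theta^{\omega^e}(e)\big]\ge\frac{\alpha}{2\beta}\operatorname{Var}(\omega_e)\,\E[\Psi_\theta(e)^2].
$$
The right side is positive for $e=(0,\mathbf e_i)$ if $\theta\cdot\mathbf e_i\neq0$, because $\E\Psi_\theta(e)=\theta\cdot\mathbf e_i$.
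\end{proof}

\section{Coarse-graining at the wavelength}\label{s:coarse}

Fix a real radial function $\chi\in C_c^\infty(\R^d)$ such that $\hat\chi>0$ and $4\pi^{-2}\alpha|k|^2+\hat\chi(k)^2\ge5$ everywhere. One can take $\hat\chi(k)=C(\hat\chi_0(k)^2+\hat\chi_0(sk)^2)$ for a radial bump function $\chi_0$, with $s$ chosen so that the two terms have no common zero. We denote by $h$ the value of $\hat\chi^2$ on the unit sphere, and set $\chi_y=\chi(\cdot-y)$.

Let $\Pi$ be the convolution by $\chi$ on $\eps\Z^d$. Its symbol $\hat\chi_\eps$ converges uniformly to $\hat\chi$, and $|\hat\chi_\eps(k)|\le C_n\la k\ra^{-n}$ for every $n$. For small $\eps$, we thus have $\cH+\Pi^2\ge4$. For $|z|\le3$, define
$$
N=(\cH+\Pi^2-z)^{-1},\qquad A=\Pi N\Pi,\qquad W=A-\bar A .
$$
When $\Im z>0$, define also
$$
G=(\cH-z)^{-1},\qquad S=\Pi G\Pi,\qquad R=1+S .
$$
The identities $G=N+N\Pi^2G=N+G\Pi^2N$ give
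\begin{equation}\label{BS}
R=(1-A)^{-1}.
\end{equation}
The kernels of $A$ and $S$ are symmetric. Let $u_y=N\chi_y$. Its homogenized counterpart is $\bar u_y=\bar u(\cdot-y)$, where $\bar u$ is the Schwartz function with Fourier transform
$$
n_z(k)=\frac{\hat\chi(k)}{|k|^2+\hat\chi(k)^2-z}.
$$

\begin{lem}\label{l:u}
Uniformly over $|z|\le3$ and $y$, one has for every $\omega$
\begin{equation}\label{uCT}
\|e^{c|\cdot-y|}u_y\|_2+\|e^{c|\cdot-y|}\nabla u_y\|_2\le C,
\end{equation}
and for every $p\ge4$,
\begin{equation}\label{umom}
[\nabla u_y(e)]_p\le C_p,\qquad\int e^{c_p|e-y|}[\nabla u_y(e)]_p^4\dd e\le C_p .
\end{equation}
Moreover, $\E\|u_y-\bar u_y\|_2^2+\E\|\nabla u_y-\Psi_{\nabla\bar u_y}\|_4^4\to0$.
\end{lem}
\begin{proof}
The real part of the form of $\cH+\Pi^2-z$ is at least $c(\|u\|_2^2+\|\nabla u\|_2^2)$. Since $\chi$ has compact support, this survives conjugation by $e^\phi$ when $\phi$ is bounded and has a small Lipschitz constant. Estimate \eqref{uCT} follows.

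Write $u=u_y$ and $J=(1+\cH)^{-1}$. Then $u=J(\chi_y-\Pi^2u)+(z+1)Ju$, and $\chi_y-\Pi^2u$ is bounded. The operator $J$ is a contraction on $L^\infty$, and by (Q1), $J^m$ maps $L^2$ to $L^\infty$ when $m>d/4$. Iterating the identity $m$ times gives $\|u\|_\infty\le C$.

Hence $\cH u=\chi_y-\Pi^2u+zu$ is bounded, and $\|e^{c|\cdot-y|}\cH u\|_2\le C$. In the representation (Q2) of $\nabla u(e)$, we use the first bound within distance $1$ of $e$, and the second one with the Cauchy--Schwarz inequality elsewhere. This gives the first part of \eqref{umom}. The second part follows from it, \eqref{uCT}, H\"older's inequality, and $[X]_p\le[X]_2^{\vartheta}[X]_{2p}^{1-\vartheta}$ with $\vartheta=1/(p-1)$.

For the convergence, we may take $y=0$. Apply (Q3) to $f=(1-\Delta)\bar u$. Since $v-\bar u\to0$ in $L^2(\mathrm{d}x\dd\P)$, we get $(\cH+\Pi^2-z)(u-v)\to0$ in this space. By coercivity, $u-v$ and its gradient tend to $0$. This proves the claim with $L^2$ in place of $L^4$, and we interpolate with the bound in $L^8(\mathrm{d}e\dd\P)$ given by \eqref{umom} and (Q3). The convergence is uniform in $z$ by equicontinuity.
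\end{proof}

\begin{prop}\label{p:A}
The following holds uniformly over $|z|,|z_1|,|z_2|\le3$.
\begin{enumerate}
\item One has $|A(x,y)|\le Ce^{-c|x-y|}$. If $\omega=\omega'$ outside a set $B$, then
$$
|A^\omega(x,y)-A^{\omega'}(x,y)|\le Ce^{-c\operatorname{dist}(x,B)-c\operatorname{dist}(y,B)}.
$$
\item One has $|\bar A(k,z)|\le\hat\chi_\eps(k)^2$. On compact subsets of $\R^d\times\{|z|<3\}$, the symbol $\bar A(k,z)$ converges with all its derivatives to $\hat\chi(k)n_z(k)$.
\item One has $[W(x,y)]_p\le C_p\lambda$, and, writing $W_j=W(z_j)$,
$$
\big|\E[W_1(x,y)W_2(x',y')]\big|\le C\lambda^2e^{-c\operatorname{diam}\{x,y,x',y'\}}.
$$
\item For every multiplier $b$, the symbol of $\E[W_1b(\sD)W_2]$ is $\lambda^2\int\Sigma_\eps(k,k')b(k')\db k'$, where $\Sigma_\eps$ is bounded in $C^1$. If $z_1,z_2\to1$, then locally uniformly,
$$
\Sigma_\eps(k,k')\to n_1(k)^2\,n_1(k')^2\,\sQ(k,k'),
$$
and the symbol of $\lambda^{-2}\E[W_1W_2]$ converges to a fixed real function.
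\end{enumerate}
Parts (3) and (4) remain true if the kernel of $W_1$ is multiplied by $e^{-i\lambda^2q\cdot(x-y)}$, for a fixed $q\in\R^d$.
\end{prop}
\begin{proof}
We have $A(x,y)=\int\chi_xu_y$ and
\begin{equation}\label{diffA}
A^\omega(x,y)-A^{\omega'}(x,y)=-\int(\omega_e-\omega'_e)\,\nabla u_x^\omega(e)\,\nabla u_y^{\omega'}(e)\dd e ,
\end{equation}
so (1) follows from \eqref{uCT}. The bound in (2) holds because $\|N\|\le1$. The kernel of $\bar A$ converges by Lemma~\ref{l:u}, it decays exponentially, and it is analytic in $z$. This proves (2).

Take $\omega'=\omega^e$ in \eqref{diffA}. The integral then has a single term, of weight $\eps^d$. By (Q4) and \eqref{umom},
$$
[W(x,y)]_p^2\le C_p\,\eps^d\int[\nabla u_x(e)]_{2p}^2[\nabla u_y(e)]_{2p}^2\dd e\le C_p\lambda^2 .
$$
Next, $W(x,y)$ is the orthogonal sum over $e$ of the martingale differences $-\eps^dm_e(x,y)$, where
$$
m_e(x,y)=\E\big[(\omega_e-\omega_e')\nabla u_x^\omega(e)\nabla u_y^{\omega^e}(e)\,\big|\,\mathcal F_e\big].
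$$
(This decomposition is clear for functions of finitely many conductances, and extends by density.) Hence
$$
\lambda^{-2}\E[W_1(x,y)W_2(x',y')]=\int\E[m_e(x,y)m_e(x',y')]\dd e,
$$
with $z_1$ in the first factor and $z_2$ in the second. H\"older's inequality and \eqref{umom} complete the proof of (3).

The formula in (4) holds with
$$
\Sigma_\eps(k,k')=\lambda^{-2}\iiint\E[W_1(0,x)W_2(y,y')]\,e^{ik'\cdot(x-y)+ik\cdot y'}\dd x\dd y\dd y',
$$
which is bounded in $C^1$ by (3). Since $\omega^e$ has the law of $\omega$, Lemma~\ref{l:u} shows that $m_e(x,y)-Y_e(\nabla\bar u_x(e),\nabla\bar u_y(e))$ tends to $0$ in $L^2(\mathrm{d}e\dd\P)$. As $Y_e$ is stationary, the rescaled covariance is asymptotic to
$$
\int_{\R^d}\sum_{i=1}^d\E\big[Y_{(0,\mathbf e_i)}(\nabla\bar u_x,\nabla\bar u_y)\,Y_{(0,\mathbf e_i)}(\nabla\bar u_{x'},\nabla\bar u_{y'})\big],
$$
where $\bar u$ is taken at $z=1$ and is real. We can pass to the limit in $\Sigma_\eps$ by (3). The limit is computed from $\int\nabla\bar u_x(s)e^{ik\cdot x}\dd x=ik\,n_1(k)e^{ik\cdot s}$ and the symmetry of $Y_e$. The symbol of $\lambda^{-2}\E[W_1W_2]$ converges in the same way. Its limit is real, since it is also the limit for $z_1=z_2=1$, when $W$ is self-adjoint. The additional phase tends to $1$ pointwise and changes nothing.
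\end{proof}

Let $E=E_\eps$ be real and tend to $1$. We set
$$
\ell(k)=1-\bar A(k,E),
$$
which is real and converges in $C^\infty_{\mathrm{loc}}$ to the radial function $(|k|^2-1)/(|k|^2+\hat\chi^2-1)$. Fix a thin annulus $\cA$ around the unit sphere. For small $\eps$, Proposition~\ref{p:A}(2) has the following consequences. Outside $\cA$, we have $|\ell|\ge c$. In a neighbourhood of $\cA$, we have $\partial_r\ell\ge c$, and the level sets of $\ell$ are $C^\infty$-close to spheres. Each ray $\R_+\theta$ contains exactly one zero $k_\theta$ of $\ell$, and uniformly in $\theta$,
\begin{equation}\label{shell}
k_\theta\to\theta,\qquad\nabla\ell(k_\theta)\to2\theta/h,\qquad\partial_z\bar A(k_\theta,E)\to1/h .
\end{equation}
Since $\partial_z\bar A(k,E)$ is real and at least $c$ on $\cA$, we also have, for small $\eta>0$,
\begin{equation}\label{lower}
|1-\bar A(k,E+i\eta)|\ge c\,(|\ell(k)|+\eta).
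\end{equation}

\section{The self-consistent equation}\label{s:sce}

In this section, $\bA=\bar\bA+\bW$ is a stationary operator on functions with one or two components. We assume that $\bar\bA$ is a deterministic convolution with tempered kernel. We assume that $\bW$ is diagonal, each entry being an operator $W(z)$, possibly multiplied by a phase as in Proposition~\ref{p:A}. Finally, we assume that $\bR=(1-\bA)^{-1}=1+\bS$ exists for every $\omega$, that $\bS$ is tempered, and that
$$
\bS(x,y)\prec\Lambda\qquad\text{for some }1\le\Lambda\le\lambda^{-1}.
$$
Let $\omega'$ be obtained by resampling the conductances in a set $B$. We mark with a prime the operators associated with $\omega'$, and set $\Delta=\bW-\bW'$. Then
\begin{equation}\label{resamp}
\bR-\bR'=\bR'\Delta\bR=\bR\Delta\bR',
\end{equation}
and by Proposition~\ref{p:A},
\begin{equation}\label{Delta}
\Delta(x,y)\prec\lambda,\qquad|\Delta(x,y)|\le Ce^{-c\operatorname{dist}(x,B)-c\operatorname{dist}(y,B)}.
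\end{equation}

\begin{lem}\label{l:fluct}
If $\|\bS(x,\cdot)\|_4+\|\bS(\cdot,x)\|_4\prec K$ with $K\ge1$, then $(\bS-\bar\bS)(x,y)\prec\lambda K^2$.
\end{lem}
\begin{proof}
Group the edges into unit cubes indexed by $j\in\Z^d$, and use the superscript $j$ when the $j$-th cube is resampled. By \eqref{resamp}, $\bR-\bR^j=\bR T_j\bR$ with $T_j=\Delta-\Delta\bR^j\Delta$. Let
$$
\tau_j=\sup_{x,y}\ \la x-j\ra^{d+1}\la y-j\ra^{d+1}|T_j(x,y)| .
$$
By \eqref{Delta}, only the points within distance $\eps^{-\delta}$ of $j$ contribute non-negligibly to $\tau_j$ and to the integrals defining $T_j$. Since $\bR^j$ has the law of $\bR$, we get $\tau_j\prec\lambda+\lambda^2\Lambda\le2\lambda$. Also, $\tau_j\le\eps^{-C}$ surely. Now
$$
|(\bS-\bS^j)(x,y)|\le\tau_j\,F_x(j)\,\tilde F_y(j),
$$
where
$$
F_x(j)=\la x-j\ra^{-d-1}+\int|\bS(x,x')|\,\la x'-j\ra^{-d-1}\dd x'
$$
and $\tilde F_y$ is defined likewise with $\bS(\cdot,y)$. By Jensen's inequality, $F_x$ and $\tilde F_y$ have $\ell^4(\Z^d)$ norms $\prec K$. Since $\bS$ is tempered, the cubes with $|j-x|>\eps^{-C'}$ contribute at most $\lambda^2$ to $\sum_j|(\bS-\bS^j)(x,y)|^2$, if $C'$ is large. Over the other cubes, $\max\tau_j\prec\lambda$. The sum is thus $\prec\lambda^2K^4$, and (Q4) concludes.
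\end{proof}

\begin{lem}\label{l:sce}
Assume that $\|\bR e_k\|_*\le C/\eta$ for all $k$, where $\eps^C\le\eta\le1$. Then
\begin{equation}\label{sce1}
(1-\bar\bA(k))\bar\bR(k)-1\prec\lambda^2\Lambda/\eta .
\end{equation}
If moreover $(\bS-\bar\bS)(x,y)\prec\sigma$, then with $\boldsymbol\Theta=\E[\bW\bar\bR\bW]$,
\begin{equation}\label{sce2}
(1-\bar\bA(k)-\boldsymbol\Theta(k))\bar\bR(k)-1\prec\lambda^2(\sigma+\lambda\Lambda^2)/\eta .
\end{equation}
\end{lem}
\begin{proof}
Let $v=\bR e_k$. It is surely bounded by $\eps^{-C}$, and $[v(y)]_2\le C/\eta$ for every $y$. Since $(1-\bar\bA)\bR=1+\bW\bR$, the left side of \eqref{sce1} is $\E[(\bW v)(0)]$. Let $\varrho=\eps^{-\delta}$, and let $B_r$ be the ball of radius $r$ around $0$. We write $\simeq$ for equality up to a negligible error. Powers of $\varrho$ are harmless, since $\delta$ is arbitrary.

\step{1} Let $\omega'$ be obtained by resampling $B_\varrho$. By Proposition~\ref{p:A}(1), the row $\bW(0,\cdot)$ differs negligibly in $L^1$ from its conditional expectation given the conductances in $B_\varrho$. The latter is centred and independent of $\omega'$. Hence,
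\begin{equation}\label{indep}
\E[(\bW f)(0)]\simeq0\quad\text{if $f$ is a function of $\omega'$ bounded by $\eps^{-C}$.}
\end{equation}
With $f=\bR'e_k$ and \eqref{resamp}, this gives
$$
\E[(\bW v)(0)]\simeq\E\int(\bW\bR'\Delta)(0,y)\,v(y)\dd y .
$$
By \eqref{Delta} and the decay of $\bW$, all variables of integration can be restricted to $B_{2\varrho}$. Thus $(\bW\bR'\Delta)(0,y)\prec\varrho^C\lambda^2\Lambda$, and the Cauchy--Schwarz inequality proves \eqref{sce1}.

\step{2} In the same way, replacing $\bR'$ by $\bar\bR$ costs an error $\prec\varrho^C\lambda^2\sigma/\eta$. We are left with $\E\int P(y)v(y)\dd y$, where $P(y)=(\bW\bar\bR\Delta)(0,y)\prec\varrho^C\lambda^2\Lambda$. By \eqref{indep} with $f=\bar\bR\bW'e_k$,
$$
\int\E[P(y)]\,\E[v(y)]\dd y=\E[(\bW\bar\bR\Delta e_k)(0)]\,\bar\bR(k)\simeq\boldsymbol\Theta(k)\bar\bR(k).
$$
It remains to bound $\E[(P(y)-\E P(y))v(y)]$ for $y\in B_{2\varrho}$. Up to a negligible error, $P(y)$ depends only on the restrictions of $\omega$ and $\omega'$ to $B_{3\varrho}$. Let $\omega''$ be obtained from $\omega$ by a new, independent resampling of $B_{3\varrho}$, and let $v''=\bR''e_k$. Then $\E[(P(y)-\E P(y))v''(y)]\simeq0$. Moreover, $v-v''=\bR''(\bW-\bW'')v$, so H\"older's inequality gives $[v(y)-v''(y)]_{3/2}\prec\varrho^C\lambda\Lambda/\eta$. The remaining term is thus $\prec\varrho^C\lambda^3\Lambda^2/\eta$.
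\end{proof}

\section{Resolvent estimates}\label{s:apriori}

We now check the assumptions of section~\ref{s:sce} at distance $\lambda^2$ from the spectrum. The trivial bound $\|S(\cdot,x)\|_4^4\le\|S(\cdot,x)\|_\infty^2\|S(\cdot,x)\|_2^2$ would give $K^2=\lambda^{-1}$ there, and Lemma~\ref{l:fluct} would be empty. We need to gain a power of $\eps$. Let
$$
M=\eps^{1/4}\lambda^{-1}.
$$

\begin{prop}\label{p:apriori}
Let $z=E+i\eta$, where $E\to1$ and $\eta/\lambda^2$ is a positive constant. Then
$$
S(x,y)\prec1,\qquad\|G\chi_x\|_2\prec\lambda^{-1},\qquad\|S(\cdot,x)\|_4\prec M^{1/2},
$$
and for every ball $B$ whose radius is a fixed power of $\eps$,
$$
\|\1_B\Pi G\|_{2\to4}+\|\1_B\Pi G^*\|_{2\to4}\prec\lambda^{-1}M^{1/2}.
$$
\end{prop}
\begin{proof}
We let $\eta$ vary, with $E$ kept the same. We use the Ward identity
\begin{equation}\label{ward}
\eta\|G\Pi g\|_2^2=\la g,(\Im S)g\ra,\qquad\text{in particular}\quad\eta\|G\chi_x\|_2^2=\Im S(x,x).
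\end{equation}
For $\eta\le\eta_*$, let $G_*$ and $S_*$ be the operators at $E+i\eta_*$. Then
\begin{equation}\label{mono}
S-S_*=i(\eta-\eta_*)\Pi G_*G\Pi,\qquad |G|\le(\eta_*/\eta)|G_*|,
\end{equation}
the second relation being between functions of $\cH$. Together with \eqref{ward}, this shows that $S_*(x,y)\prec1$ implies $S(x,y)\prec\eta_*/\eta$.

Fix a large integer $m$ and let $\rho=1/m$. Let $\phi$ be a smooth cutoff equal to $1$ on $\cA$ and supported in a small neighbourhood of it. Set
$$
f=\phi\,(\ell^2+\eta^2)^{-1/2},\qquad f_1=\min(1,\hat\chi_\eps^2/\eta).
$$
We have $\int f\prec1$ and $\int f^2\le C/\eta$, and all $L^p$ norms of $f_1$ are $\prec1$.

\step{1} We show by induction that $S(x,y)\prec1$ for $\eta=\lambda^{j\rho}$, $0\le j\le2m-3$, and that for $j\ge1$,
\begin{equation}\label{symb}
|\bar S(k)|\le C(f(k)+f_1(k)).
\end{equation}
The case $j=0$ is trivial. For $j\ge1$, the induction hypothesis gives $S(x,y)\prec\Lambda=\lambda^{-\rho}$. By \eqref{ward}, $\|S(\cdot,x)\|_4^4\prec\Lambda^3/\eta$. Since $\eta\ge\lambda^{2-3\rho}$, Lemma~\ref{l:fluct} yields
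$$
(S-\bar S)(x,y)\prec\lambda\Lambda^{3/2}\eta^{-1/2}\le1 .
$$
Since $\|Re_k\|_*\le C/\eta$ and $\lambda^2\Lambda/\eta\le\lambda^{2\rho}$, we get from \eqref{sce1} and \eqref{lower} that $|\bar R(k)|\le C/(|\ell(k)|+\eta)$. We also have $|\bar S(k)|\le\hat\chi_\eps(k)^2/\eta$. This proves \eqref{symb}. Integrating it gives $\bar S(x,y)\prec1$, which closes the induction.

\step{2} In this step and the next, $\eta=\lambda^{2-3\rho}$. We show that
\begin{equation}\label{step2}
(S-\bar S)(x,y)\prec\lambda,\qquad\|S(\cdot,x)\|_4\prec1 .
\end{equation}
The level sets of $\ell$ on the support of $\phi$ have curvature bounded below. By the coarea formula and the decay of Fourier transforms of surface measures \cite[Chapter~VIII]{St93}, the kernel $\check f$ of $f(\sD)$ satisfies
\begin{equation}\label{decay}
\check f(x)\prec\la x\ra^{-(d-1)/2}.
\end{equation}
We use this bound on $\{|x|\le1/\eta\}$, and combine it with $\|\check f\|_2^2\le C/\eta$ outside. Since $d\ge2$, we obtain $\|\check f\|_4\prec1$. The Hausdorff--Young inequality gives $\|\check f_1\|_4\prec1$. For any symbol $g$, the norm $\|\check g\|_4^2$ is a multiple of $\|g*g\|_2$, so it can only increase when $g$ is replaced by a majorant of $|g|$. Hence \eqref{symb} gives $\|\bar S(\cdot,x)\|_4\prec1$.

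Suppose that $(S-\bar S)(x,y)\prec\sigma$. By \eqref{ward} and Step 1, $\|(S-\bar S)(\cdot,x)\|_2^2\prec1/\eta$. Therefore,
$$
\|S(\cdot,x)\|_4^2\prec1+\sigma\eta^{-1/2}.
$$
Lemma~\ref{l:fluct} then allows us to replace $\sigma$ by $\lambda+\sigma\lambda\eta^{-1/2}=\lambda+\lambda^{3\rho/2}\sigma$. Starting from $\sigma=1$, we reach \eqref{step2} after finitely many iterations.

\step{3} We show that
\begin{equation}\label{step3}
\|\1_B\Pi G\|_{2\to4}^2\prec M/\eta .
\end{equation}
By duality and \eqref{ward}, we must bound $\la g,(\Im S)g\ra$ over $g$ supported in $B$ with $\|g\|_{4/3}=1$. By \eqref{symb},
$$
\Im S\le Cf(\sD)+Cf_1(\sD)+\Im(S-\bar S).
$$
We estimate the $L^{4/3}\to L^4$ norm of each term. The operator $\1_B(S-\bar S)\1_B$ has norm $\prec\lambda$ from $L^1$ to $L^\infty$ by \eqref{step2}, and at most $C/\eta$ on $L^2$. By the Riesz--Thorin theorem, it contributes $\prec(\lambda/\eta)^{1/2}\le\lambda^{-1/2}$. By Young's inequality, $f_1(\sD)$ contributes at most $\|\check f_1\|_2\prec1$.

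Finally, split $\check f$ at the radius $r=\eta^{-1/d}$. By \eqref{decay}, the inner part has $L^2$ norm $\prec r^{1/2}\le\lambda^{-1/2}$. Convolution by the outer part has norm $\prec r^{-1/2}$ from $L^1$ to $L^\infty$, and norm $\prec\eta^{-1}+r^d=2\eta^{-1}$ on $L^2$. It contributes $\prec\eta^{-1/2+1/(4d)}\le M$. Since $\lambda^{-1/2}\le M$, we have proved \eqref{step3}.

\step{4} Now let $\eta$ be as in the statement, and $\eta_*=\lambda^{2-3\rho}$. We insert the results of Steps 1--3 for $G_*$ in \eqref{mono}. This gives all the announced bounds, up to a factor $\lambda^{-C\rho}$ with an absolute constant $C$. For instance,
$$
\|\1_B(S-S_*)(\cdot,x)\|_4\le\eta_*\|\1_B\Pi G_*\|_{2\to4}\|G\chi_x\|_2\prec\lambda^{-3\rho}M^{1/2}.
$$
Since $\rho$ is arbitrarily small, the proposition follows.
\end{proof}

\section{Rayleigh's law}\label{s:ray}

Until the proof of Theorem~\ref{t:ray}, we write $\gamma(\theta)$ for the integral in \eqref{defgamma}. It is positive, since $\sk$ is continuous, non-negative, and positive on the diagonal.

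\begin{prop}\label{p:symbol}
There is a function $\nu$ on $\mathbb S^{d-1}$, with $\Im\nu(\theta)=-\gamma(\theta)$, such that the following holds. Let $E\to1$, fix $w$ with $\Im w>0$, and let $z=E+2\lambda^2w$. Then
\begin{equation}\label{Rbound}
|\bar R(k)|\le\frac{C}{|\ell(k)|+\lambda^2},\qquad\int\Im\bar S(k)\dd k\le C .
\end{equation}
If $k\to\theta\in\mathbb S^{d-1}$ and $h\,\ell(k)/(2\lambda^2)\to s\in\R$, then
\begin{equation}\label{Rlimit}
\frac{2\lambda^2}{h}\,\bar R(k)\to\frac{1}{s+\nu(\theta)-w}.
\end{equation}
\end{prop}
\begin{proof}
By Proposition~\ref{p:apriori} and Lemma~\ref{l:fluct}, we can apply Lemma~\ref{l:sce} with $\Lambda=1$ and $\sigma=\lambda M=\eps^{1/4}$. With $\Theta=\E[W\bar RW]$ and $Z(k)=1-\bar A(k,z)-\Theta(k)$, we get
\begin{equation}\label{ZR}
Z(k)\bar R(k)=1+O(\eps^{1/5}).
\end{equation}
Since $\bar S(x,y)\prec1$, Proposition~\ref{p:A} shows that $Z-\ell$ and its gradient are $\prec\lambda^2$.

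\step{1} We first locate the pole. By \eqref{ZR}, $|\bar R(k_\theta)|\to\infty$. Jensen's inequality gives $\Im\bar G(k)\ge\Im z\,|\bar G(k)|^2$, and $\bar R=1+\hat\chi_\eps^2\bar G$. Hence $\Im(1/\bar R(k_\theta))\le-c\lambda^2$. Since $\eps^{1/5}Z(k_\theta)=o(\lambda^2)$, it follows from \eqref{ZR} that
$$
\Im Z(k_\theta)\le-c\lambda^2 .
$$
For $k=r\theta\in\cA$, we have $|k-k_\theta|\le C|\ell(k)|$, so $Z(k)-\ell(k)-Z(k_\theta)\prec\lambda^2|\ell(k)|$. The lower bound just obtained also gives $|\ell(k)|\prec|\ell(k)+Z(k_\theta)|$. Therefore,
\begin{equation}\label{pole}
\bar R(r\theta)=\frac{1+O(\eps^{1/5})}{\ell(r\theta)+Z(k_\theta)}\qquad(r\theta\in\cA).
\end{equation}

\step{2} Let $g_\eps$ be bounded in $C^1$ and converge locally uniformly to $g$. We claim that
\begin{equation}\label{plemelj}
\int g_\eps(k)\bar S(k)\db k\to\int\frac{g(k)\hat\chi(k)^2}{|k|^2-1-i0}\db k .
\end{equation}
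Since $|\bar S|\le C\lambda^{-2}\hat\chi_\eps^2$, we can discard the region $|k|>\eps^{-\delta}$. Outside $\cA$, we have $\bar S=(1-\ell)/\ell+O(\eps^{1/5})$ and $|1-\ell|\le\hat\chi_\eps^2$, so this part converges if $\delta$ is small.

In $\cA$, the error in \eqref{pole} contributes $O(\eps^{1/5}|\log\eps|)$. On each ray, we use $s=\ell(r\theta)$ as variable. The main term becomes $\int J_\eps(s)(s+Z(k_\theta))^{-1}\dd s$, where $J_\eps$ is bounded in $C^1$ and converges uniformly, while $Z(k_\theta)\to0$ in the lower half-plane. Subtracting the value of $J_\eps$ at $-\Re Z(k_\theta)$ leaves a bounded integrand. The integral is thus bounded uniformly in $\theta$, and converges to $\int J(s)(s-i0)^{-1}\dd s$, where $J=\lim J_\eps$. This proves \eqref{plemelj}. The choice $g_\eps=1$ gives the second part of \eqref{Rbound}.

\step{3} We have $\Theta(k)=\E[WW](k)+\lambda^2\int\Sigma_\eps(k,k')\bar S(k')\db k'$. By Proposition~\ref{p:A}(4) and \eqref{plemelj}, $\lambda^{-2}\Theta$ converges locally uniformly to a function $\Theta_0$ that depends neither on $w$ nor on the sequence $E$. On the unit sphere, $n_1^2=1/h$, so
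$$
\Im\Theta_0(\theta)=\frac{\pi}{2(2\pi)^d}\int h^{-2}\,\sQ(\theta,\theta')\,h\dd\theta'=\frac{2\gamma(\theta)}{h}.
$$
Let $\nu=-h\Theta_0/2$. By \eqref{shell}, uniformly in $\theta$,
$$
Z(k_\theta)=\frac{2\lambda^2}{h}\big(\nu(\theta)-w+o(1)\big).
$$
Inserting this in \eqref{pole} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ray}]
Let $\eps=|\xi|$ and $k=\xi/\eps$. By compactness, we may assume that $k\to\theta$. By Proposition~\ref{p:A}(2), there is $E\to1$ such that $\bar A(k,E)=1$, that is, $\ell(k)=0$. Let $X=(\cH-E)/(2\lambda^2)$. By \eqref{Rlimit}, for $\Im w>0$,
$$
\la e_k,(X-w)^{-1}e_k\ra_*=2\lambda^2\,\frac{\bar R(k)-1}{\hat\chi_\eps(k)^2}\to\frac1{\nu(\theta)-w}.
$$
The limit is the Stieltjes transform of the Cauchy law with centre $\Re\nu(\theta)$ and half-width $\gamma(\theta)$. The spectral measure of $X$ at $e_k$ thus converges weakly to this law. Since
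\begin{equation}\label{sqrt}
\lambda^{-2}\big(\sqrt{E+2\lambda^2x}-\sqrt E\big)\to x\quad\text{locally uniformly,}
\end{equation}
so does the law of $\eps^{-d-1}(s-\eps\sqrt E)$ under $\mu_\xi(\mathrm{d}s)$. The medians converge as well. This gives $\Omega(\xi)\sim|\xi|$ and the convergence of the recentred law, with half-width $\gamma(\theta)$.

The measure $\mu_\xi$ is invariant under permutations and sign changes of the coordinates of $\xi$, hence so is $\gamma(\theta)$. But $\gamma(\theta)$ is a quadratic form in $\theta$, so it is constant on the sphere. Statement \eqref{e:ray} is the locally uniform convergence of characteristic functions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:time}]
Let $m_t(\xi)=\int e^{-its}\mu_\xi(\mathrm{d}s)$, so that $\E U_t=m_t(\sD)$. Since $U_t$ is unitary, the two quantities to be estimated are equal to
$$
2\int\big(1-\Re(e^{it\Omega}m_t)\big)|\hat\psi^\eps|^2\db\xi\qquad\text{and}\qquad\int(1-|m_t|^2)|\hat\psi^\eps|^2\db\xi .
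$$
It suffices to apply \eqref{e:ray}.
\end{proof}

\section{Radiative transfer}\label{s:rte}

Fix $q\in\R^d$ and $b\in C_c^\infty(\R^d)$. Let $M_q$ be the multiplication by $e^{i\lambda^2q\cdot x}$. The operator $\cH_q=M_q^*\cH M_q$ is stationary. The averaged evolution of the observable $M_qb(\sD)$ is
$$
\E\big[e^{it\lambda^{-2}\sqrt{\cH}}M_qb(\sD)e^{-it\lambda^{-2}\sqrt{\cH}}\big]=M_q\,\mathsf m_\eps(t,\sD),
$$
where
$$
\mathsf m_\eps(t,k)=\big\la e^{-it\lambda^{-2}\sqrt{\cH_q}}e_k,\ b(\sD)e^{-it\lambda^{-2}\sqrt{\cH}}e_k\big\ra_* .
$$
Note that $|\mathsf m_\eps|\le\sup|b|$. Define
$$
\cK f(r\theta)=\int\sk(\theta,\theta')f(r\theta')\dd\theta',\qquad\cL=i\theta\cdot q+r^{d+1}(\cK-2\gamma).
$$
On each sphere, $\cL$ generates a semigroup of contractions for the uniform norm.

\begin{prop}\label{p:kin}
One has $\mathsf m_\eps(t,k)\to e^{t\cL}b(k)$, locally uniformly over $t\ge0$ and $k\neq0$.
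\end{prop}
\begin{proof}
It suffices to consider $k=k_\eps\to k_0\ne0$. Replacing $\eps$ by $|k_0|\eps$, and rescaling $t$, $q$ and $b$ accordingly, we may assume that $k_0=\theta_0$ is a unit vector. We choose $E\to1$ so that $\ell(k_\eps)=0$.

For $\varphi\in C_c^\infty(\R^d)$, let $\Phi$ be the convolution by $\varphi$ on $\eps\Z^d$, with symbol $\hat\varphi_\eps$. The functions $\hat\chi^2\hat\varphi$ are dense in $C_0(\R^d)$, because $\hat\chi>0$. Both sides of the statement are contractions in $b$ for the uniform norm. We may therefore replace $b(\sD)$ by the multiplier with symbol $b_\eps(k)=\hat\chi_\eps(k+\lambda^2q)\hat\varphi_\eps(k)\hat\chi_\eps(k)$, and $b$ by its uniform limit $\hat\chi^2\hat\varphi$.

\step{1} Fix $w_1,w_2$ in the upper half-plane, and let $z_j=E+2\lambda^2w_j$. The index $1$ denotes operators taken at $z_1$ and conjugated by $M_q$, such as $R_1=M_q^*R(z_1)M_q$. The index $2$ denotes operators taken at $z_2$. By \eqref{BS}, we are in the setting of section~\ref{s:sce} with
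$$
\bA=\begin{pmatrix}A_1^*&\lambda^2\Phi\\0&A_2\end{pmatrix},\qquad
\bR=\begin{pmatrix}R_1^*&\lambda^2R_1^*\Phi R_2\\0&R_2\end{pmatrix}.
$$
Proposition~\ref{p:apriori} shows that $\bS(x,y)\prec1$, and that the rows and columns of $\bS$ have $L^4$ norms $\prec M^{1/2}$. Indeed, the only new term is $\lambda^2S_1^*\Phi S_2$. Its entries are bounded by
$$
C\lambda^2\|G(z_1)\chi_x\|_2\|G(z_2)\chi_y\|_2\prec1,
$$
and the $L^4(B)$ norms of its columns by
$$
C\lambda^2\|\1_B\Pi G(z_1)^*\|_{2\to4}\|G(z_2)\chi_y\|_2\prec M^{1/2}.
$$
Rows are treated likewise. Moreover, $\|\bR e_k\|_*\le C\lambda^{-2}$. By Lemmas~\ref{l:fluct} and~\ref{l:sce},
\begin{equation}\label{matrix}
(1-\bar\bA(k)-\boldsymbol\Theta(k))\bar\bR(k)=1+O(\eps^{1/5}).
\end{equation}

Let $V(k)=\lambda^2\la R_1e_k,\Phi R_2e_k\ra_*$ be the upper right entry of $\bar\bR(k)$. The upper right entry of $\bar\bA+\boldsymbol\Theta$ is $\lambda^2g_\eps$, where
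\begin{equation}\label{defg}
g_\eps(k)=\hat\varphi_\eps(k)+\int\Sigma_\eps(k,k')V(k')\db k'.
\end{equation}
Here $\Sigma_\eps$ is associated with $W_1^*$ and $W_2$. Proposition~\ref{p:A}(4) applies to it, since $W(z)^*=W(\bar z)$.

The Ward identity in $\mathcal V_k$ gives $\lambda^2\|S_je_k\|_*^2\le C\Im\bar S_j(k)$, and so
$$
|V|\le C\big(\lambda^2|\hat\varphi_\eps|+\Im\bar S_1+\Im\bar S_2\big).
$$
Hence $\int|V|\le C$ by \eqref{Rbound}, and the region $|k|>\eps^{-\delta}$ contributes $o(1)$ to this integral. In particular, $g_\eps$ is bounded in $C^1$. Since $\lambda^2\bar R_2$ is bounded, the first row of \eqref{matrix} now yields
\begin{equation}\label{V}
V=\lambda^2\,\ov{\bar R_1}\,\bar R_2\,g_\eps+O\big(\eps^{1/5}|\bar R_1|\big).
\end{equation}

\step{2} Let $g$ be a subsequential limit of $g_\eps$. We insert \eqref{V} in \eqref{defg}. By \eqref{Rbound}, the error term and the region outside $\cA$ contribute $o(1)$. In $\cA$, we use the variable $s=h\ell(r\theta)/(2\lambda^2)$ on each ray. For fixed $s$, we have $\mathrm{d}r/\mathrm{d}s\sim\lambda^2$ by \eqref{shell}.

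The limit of $\bar R_2$ is given by \eqref{Rlimit}. Since $\bar R_1(k)$ is the symbol of $\E R(z_1)$ at $k+\lambda^2q$, the same formula holds for $\bar R_1$, with $\nu(\theta)$ replaced by $\nu_1(\theta)=\nu(\theta)+\theta\cdot q$. By \eqref{Rbound}, the integrand is dominated by $C/(1+s^2)$. The radial integral of $\lambda^2\ov{\bar R_1}\bar R_2$ thus converges to
$$
\frac{h^2}{4}\int_\R\frac{\mathrm{d}s}{(s+\ov{\nu_1-w_1})(s+\nu-w_2)}=\frac{\pi h^2/2}{\zeta+2\gamma-i\theta\cdot q},\qquad\zeta=-i(w_2-\bar w_1).
$$
On the unit sphere, $\Sigma_\eps\to h^{-2}\sQ$ and $b=h\hat\varphi$. There, we obtain
$$
hg=b+\cK f,\qquad\text{where}\quad f=\frac{hg}{\zeta+2\gamma-i\theta\cdot q}.
$$
This says that $(\zeta-\cL)f=b$. Since $\Re\zeta>0$, it determines $f$, and hence $g$ on the sphere.

Let $X_1=(\cH_q-E)/(2\lambda^2)$ and $X_2=(\cH-E)/(2\lambda^2)$. As $R_j=1+S_j$,
$$
\big\la(X_1-w_1)^{-1}e_{k_\eps},\ b_\eps(\sD)(X_2-w_2)^{-1}e_{k_\eps}\big\ra_*=\frac{4\lambda^2}{h}V(k_\eps)+o(1).
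$$
By \eqref{V} and \eqref{Rlimit}, this converges to the value at $\theta_0$ of
\begin{equation}\label{laplace}
\frac{b+\cK(\zeta-\cL)^{-1}b}{\ov{(\nu_1-w_1)}\,(\nu-w_2)}.
\end{equation}

\step{3} For $t_1,t_2\ge0$, let
$$
F_\eps(t_1,t_2)=\la e^{-it_1X_1}e_{k_\eps},\ b_\eps(\sD)e^{-it_2X_2}e_{k_\eps}\ra_* .
$$
By \eqref{Rlimit}, the spectral measures of $X_1$ and $X_2$ at $e_{k_\eps}$ converge to Cauchy laws. They are therefore tight, and the functions $F_\eps$ are bounded and equicontinuous. Step 2 says that their double Laplace transforms $\iint e^{-it_1\bar w_1+it_2w_2}F_\eps$ converge to \eqref{laplace}. This is the double Laplace transform of the value at $\theta_0$ of
$$
F(t_1,t_2)=e^{it_1\bar\nu_1-it_2\nu}\,b+\int_0^{\min(t_1,t_2)}e^{i(t_1-s)\bar\nu_1-i(t_2-s)\nu}\,\cK e^{s\cL}b\dd s .
$$
Hence $F_\eps\to F$ locally uniformly. Since $i(\bar\nu_1-\nu)=i\theta\cdot q-2\gamma$, Duhamel's formula gives $F(t,t)=e^{t\cL}b(\theta_0)$. Finally, tightness and \eqref{sqrt} show that $\mathsf m_\eps(t,k_\eps)-F_\eps(t,t)\to0$, locally uniformly in $t$.
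\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rte}]
Write $b(y,k)=\int e^{iq\cdot y}b^q(k)\db q$. In the rescaled variables, $\Op_\eps(b)=\int M_qb^q(\sD)\db q$, and the solution of \eqref{rte} is $b_t(y,k)=\int e^{iq\cdot y}e^{t\cL}b^q(k)\db q$. The difference to be estimated is thus at most
$$
\int\ \sup_{t\le T,\ 1/K\le|k|\le K}\big|\mathsf m_\eps(t,k)-e^{t\cL}b^q(k)\big|\db q ,
$$
where $\mathsf m_\eps$ is associated with $q$ and $b^q$. The integrand tends to $0$ by Proposition~\ref{p:kin}. It is bounded by $2\sup|b^q|$, which is integrable in $q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:loc}]
We return to $\Z^d$. Let $B=e^{i\eps^{d+1}q\cdot x}\,b(\sD/\eps)$, where $|q|=1/(4K)$ and $b\in C_c^\infty$ takes values in $[0,1]$. If $b=1$ on a large enough ball, the bound on the eigenvalue gives $\|\varphi-b(\sD/\eps)\varphi\|\le1/4$ for all $\varphi\in\mathcal E_\eps$. The localization assumption then gives $|\la\varphi,B\varphi\ra|\ge1/2$.

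Let $B_t=U_{\eps^{-d-1}t}^*BU_{\eps^{-d-1}t}$ and $\tilde B=T^{-1}\int_0^TB_t\dd t$. For an eigenfunction, $\la\varphi,\tilde B\varphi\ra=\la\varphi,B\varphi\ra$, so $\|\tilde B\varphi\|\ge1/2$. By translation covariance, and then Bessel's inequality,
$$
\frac14\,\E\sum_{\varphi}|\varphi(0)|^2\le\E\sum_{\varphi}|\varphi(0)|^2\|\tilde B\varphi\|^2=\E\sum_\varphi|(\tilde B\varphi)(0)|^2\le\E\big[(\tilde B\tilde B^*)(0,0)\big].
$$
The map sending a stationary operator to the mean of its entry at $(0,0)$ is a trace. The right side is therefore equal to
$$
\frac{2\eps^d}{T^2}\,\Re\int_0^T(T-t)\int b(k)\,\mathsf m_\eps(t,k)\db k\dd t .
$$
By Proposition~\ref{p:kin} and dominated convergence, we can replace $\mathsf m_\eps(t,\cdot)$ by $e^{t\cL}b$ at a cost $o(\eps^d)$.

On $L^2$ of a ball containing the support of $b$, the operator $\cL$ is bounded and dissipative. If $\cL f=0$, then $\Re\la f,\cL f\ra=0$. Since $\sk$ is positive near the diagonal and $\mathbb S^{d-1}$ is connected, $f$ is constant on almost every sphere. Then $(\theta\cdot q)f=0$, so $f=0$. By the mean ergodic theorem, $T^{-2}\int_0^T(T-t)e^{t\cL}b\dd t$ tends to $0$ as $T\to\infty$. We conclude by letting $\eps\to0$ and then $T\to\infty$.
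\end{proof}

\begin{thebibliography}{BBLM05}

\bibitem[AKM19]{AKM19} S.~Armstrong, T.~Kuusi, J.-C.~Mourrat. \emph{Quantitative stochastic homogenization and large-scale regularity}. Springer (2019).

\bibitem[BMN17]{BMN17} J.~Ben-Artzi, D.~Marahrens, S.~Neukamm. Moment bounds on the corrector of stochastic homogenization of non-symmetric elliptic finite difference equations. \emph{Comm. Partial Differential Equations} \textbf{42} (2017).

\bibitem[BG19]{BG19} A.~Benoit, A.~Gloria. Long-time homogenization and asymptotic ballistic transport of classical waves. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{52} (2019).

\bibitem[BSW14]{BSW14} M.~Biskup, M.~Salvi, T.~Wolff. A central limit theorem for the effective conductance: linear boundary data and small ellipticity contrasts. \emph{Comm. Math. Phys.} \textbf{328} (2014).

\bibitem[BDH25]{BDH25} A.~Black, R.~Drogin, F.~Hern\'andez. Self-consistent equations and quantum diffusion for the Anderson model. Preprint (2025).

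\bibitem[BBLM05]{BBLM05} S.~Boucheron, O.~Bousquet, G.~Lugosi, P.~Massart. Moment inequalities for functions of independent random variables. \emph{Ann. Probab.} \textbf{33} (2005).

\bibitem[Bo18]{Bo18} J.~Bourgain. On a homogenization problem. \emph{J. Stat. Phys.} \textbf{172} (2018).

\bibitem[CKS87]{CKS87} E.A.~Carlen, S.~Kusuoka, D.W.~Stroock. Upper bounds for symmetric Markov transition functions. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{23} (1987).

\bibitem[Ch05]{Ch05} T.~Chen. Localization lengths and Boltzmann limit for the Anderson model at small disorders in dimension 3. \emph{J. Stat. Phys.} \textbf{120} (2005).

\bibitem[Du21]{Du21} M.~Duerinckx. Non-perturbative approach to the Bourgain--Spencer conjecture in stochastic homogenization. arXiv:2102.06319.

\bibitem[DG23]{DG23} M.~Duerinckx, A.~Gloria. Large-scale dispersive estimates for acoustic operators: homogenization meets localization. Preprint (2023).

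\bibitem[DGO20]{DGO20} M.~Duerinckx, A.~Gloria, F.~Otto. The structure of fluctuations in stochastic homogenization. \emph{Comm. Math. Phys.} \textbf{377} (2020).

\bibitem[DGR24]{DGR24} M.~Duerinckx, A.~Gloria, M.~Ruf. A spectral ansatz for the long-time homogenization of the wave equation. \emph{J. \'Ec. polytech. Math.} \textbf{11} (2024).

\bibitem[DLP24]{DLP24} M.~Duerinckx, M.~Lemm, F.~Pagano. On Bourgain's approach to stochastic homogenization. arXiv:2406.09909.

\bibitem[EKYY13]{EKYY13} L.~Erd\H{o}s, A.~Knowles, H.-T.~Yau, J.~Yin. The local semicircle law for a general class of random matrices. \emph{Electron. J. Probab.} \textbf{18} (2013).

\bibitem[ESY08]{ESY08} L.~Erd\H{o}s, M.~Salmhofer, H.-T.~Yau. Quantum diffusion of the random Schr\"odinger evolution in the scaling limit. \emph{Acta Math.} \textbf{200} (2008).

\bibitem[EY00]{EY00} L.~Erd\H{o}s, H.-T.~Yau. Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation. \emph{Comm. Pure Appl. Math.} \textbf{53} (2000).

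\bibitem[GO11]{GO11} A.~Gloria, F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} \textbf{39} (2011).

\bibitem[JSS83]{JSS83} S.~John, H.~Sompolinsky, M.J.~Stephen. Localization in a disordered elastic medium near two dimensions. \emph{Phys. Rev. B} \textbf{27} (1983).

\bibitem[KL19]{KL19} J.~Kim, M.~Lemm. On the averaged Green's function of an elliptic equation with random coefficients. \emph{Arch. Ration. Mech. Anal.} \textbf{234} (2019).

\bibitem[K\"u83]{Ku83} R.~K\"unnemann. The diffusion limit for reversible jump processes on $\Z^d$ with ergodic random bond conductivities. \emph{Comm. Math. Phys.} \textbf{90} (1983).

\bibitem[LS07]{LS07} J.~Lukkarinen, H.~Spohn. Kinetic limit for wave propagation in a random medium. \emph{Arch. Ration. Mech. Anal.} \textbf{183} (2007).

\bibitem[MP14]{MP14} A.~M{\aa}lqvist, D.~Peterseim. Localization of elliptic multiscale problems. \emph{Math. Comp.} \textbf{83} (2014).

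\bibitem[MaO15]{MaO15} D.~Marahrens, F.~Otto. Annealed estimates on the Green function. \emph{Probab. Theory Related Fields} \textbf{163} (2015).

\bibitem[Mo14]{Mo14} J.-C.~Mourrat. Kantorovich distance in the martingale CLT and quantitative homogenization of parabolic equations with random coefficients. \emph{Probab. Theory Related Fields} \textbf{160} (2014).

\bibitem[MO16]{MO16} J.-C.~Mourrat, F.~Otto. Correlation structure of the corrector in stochastic homogenization. \emph{Ann. Probab.} \textbf{44} (2016).

\bibitem[PV81]{PV81} G.C.~Papanicolaou, S.R.S.~Varadhan. Boundary value problems with rapidly oscillating random coefficients. \emph{Random fields (Esztergom, 1979)}, North-Holland (1981).

\bibitem[Ra99]{Ra99} Lord Rayleigh. On the transmission of light through an atmosphere containing small particles in suspension, and on the origin of the blue of the sky. \emph{Philos. Mag.} \textbf{47} (1899).

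\bibitem[Ro16]{Ro16} R.~Rossignol. Noise-stability and central limit theorems for effective resistance of random electric networks. \emph{Ann. Probab.} \textbf{44} (2016).

\bibitem[RPK96]{RPK96} L.~Ryzhik, G.~Papanicolaou, J.B.~Keller. Transport equations for elastic and other waves in random media. \emph{Wave Motion} \textbf{24} (1996).

\bibitem[Sp77]{Sp77} H.~Spohn. Derivation of the transport equation for electrons moving through random impurities. \emph{J. Stat. Phys.} \textbf{17} (1977).

\bibitem[St93]{St93} E.M.~Stein. \emph{Harmonic analysis}. Princeton University Press (1993).

\end{thebibliography}
\end{document}
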